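\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}

\title{\bf Boij--S\"oderberg decomposition and extremal Hilbert--Samuel functions over a regular local ring}
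\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to scalar multiples, the Betti numbers and multiplicities of the Cohen--Macaulay modules over any regular local ring, under prescribed bounds on the orders of the differentials and on the socle degree. They span a polyhedral cone, generated by graded pure resolutions, in which every point has a canonical decomposition. Thus every Cohen--Macaulay module has a graded model with proportional Betti numbers and multiplicity, with no assumption on its associated graded module. In residue characteristic zero the model has the largest Hilbert--Samuel function compatible with these invariants. As applications we obtain local multiplicity bounds, a numerical criterion for homogeneous type, and a sharp bound for the Hilbert--Samuel function of a local complete intersection.
\end{abstract}

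\section*{Introduction}

Let $(R,\n)$ be a regular local ring and $M$ a finitely generated $R$-module. The usual way to bring graded methods to bear on the minimal free resolution of $M$ is to pass to an associated graded module over the polynomial ring $P=\gr_\n(R)$. This preserves the Hilbert function, but the Betti numbers may go up. When they do not, $M$ is said to be of homogeneous type \cite{HRV}. Rossi and Sharifan \cite[Theorem 3.1]{RS} proved that this happens if the associated graded module is componentwise linear and has as many generators as $M$. In this way they carried the results on extremal Betti numbers of homogeneous ideals over to local rings. In general, however, the loss is serious: a complete intersection of codimension two can have a tangent cone with many equations and depth zero \cite[Example 1.11]{RS}.

The aim of this paper is to attach to every Cohen--Macaulay module a different graded module which, up to a scalar, has the right Betti numbers. In the graded case the Betti tables are known up to scalars. As conjectured by Boij and S\"oderberg \cite{BS} and proved by Eisenbud and Schreyer \cite{ES}, each is a unique positive combination of tables of pure resolutions along a chain of degree sequences; see \cite{EE,IMW} for extensions to complexes and to other graded rings. In the local case Berkesch, Erman, Kummini and Sam \cite{BEKS1} showed that, up to scalars, the Betti numbers alone are subject only to the positivity of the ranks of the syzygies. We show that a structure as precise as the graded one reappears once the multiplicity is recorded too.

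Let $M$ be Cohen--Macaulay of codimension $c$ and put $v(M)=(\beta_0(M),\dots,\beta_c(M);e(M))$. Let $s_i$ be the $\n$-adic order of the $i$-th differential in the minimal free resolution of $M$, and let $\rho$ be the least socle degree of an Artinian reduction of $M$. Our first main result (Theorem \ref{main}) says that $v(M)$ is a positive rational combination of the corresponding vectors of pure resolutions of types $(0=d_0<\dots<d_c)$ with
$$d_i-d_{i-1}\ge s_i\quad\text{for all } i,\qquad d_c\le c+\rho .$$
The types can be chosen to form a chain whose two ends differ by at most one in each entry, and the combination is then unique. Every such type occurs over $R$, so the cone of these vectors is completely determined (Corollary \ref{cone}). The ring $R$ may have any characteristic, mixed characteristic included.

In particular there are an integer $m>0$ and a direct sum $N$ of graded $P$-modules with pure resolutions, generated in degree zero, such that $\beta_i(N)=m\beta_i(M)$ for all $i$ and $e(N)=m\,e(M)$. The second main result (Theorem \ref{HS}) says that, if the residue field has characteristic zero, then
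$$m\,\ell(M/\n^jM)\le \ell(N/\m^jN)\quad\text{for every } j,$$
where $\m$ is the homogeneous maximal ideal of $P$. The theorem of Bigatti, Hulett and Pardue \cite{Bi,Hu,Pa}, which lies behind the bounds in \cite{RS}, gives the largest Betti numbers for a given Hilbert function. Here the roles are exchanged: we find, up to multiples, the largest Hilbert--Samuel function for given Betti numbers and multiplicity. For instance, a local complete intersection of codimension $c$ and multiplicity at most $D^c$ has Hilbert--Samuel function at most that of a regular sequence of $c$ forms of degree $D$ (Corollary \ref{CI}). We do not know whether the assumption on the characteristic is needed.

The decomposition also gives local forms of both bounds in the multiplicity conjecture of Huneke and Srinivasan (see \cite{HeS}). We prove that the lower bound is attained exactly when $\gr_\n(M)$ has a pure resolution of the expected type, in which case $M$ is of homogeneous type (Theorem \ref{mult}). Earlier criteria for the purity of $\gr_\n(M)$, due to Puthenpurakal \cite{Pu} and to Ananthnarayan, Batavia and Javadekar \cite{ABJ}, involve the acyclicity of a complex of initial forms. The present one is a single numerical equality.

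The proofs rest on the idea of \cite{ES} of pairing a resolution with a vector bundle having supernatural cohomology. The use of these bundles on the blow-up of a local ring appears in OpenAI's proof of Lech's conjecture \cite{O}. There it gives, in a much more general setting, an asymptotic form of the lower multiplicity bound with all $s_i$ equal. Lemma \ref{vanish} and the concentration argument in Theorem \ref{mult} follow that method. Here we extract an exact identity from the pairing and deduce all the inequalities defining the cone (Section 2). We triangulate the cone in Section 3. For the Hilbert--Samuel function we use instead the weight spaces of homogeneous bundles on a projective space of one more dimension (Section 4).

\section{Preliminaries on local and pure resolutions}

Throughout, $(R,\n,k)$ is a regular local ring of dimension $n$, with regular parameters $x_1,\dots,x_n$. We write $P=\gr_\n(R)=k[X_1,\dots,X_n]$ and $\m=(X_1,\dots,X_n)$. Powers of ideals with exponent $\le 0$ are the unit ideal. We denote by $M$ a nonzero finitely generated Cohen--Macaulay $R$-module of codimension $c\ge1$, with multiplicity $e(M)$ and minimal free resolution
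$$\FF:\quad 0\to F_c\xrightarrow{\delta_c}\cdots\to F_1\xrightarrow{\delta_1}F_0,\qquad \beta_i(M)=\rank F_i .$$
The vector $v(M)=(\beta_0(M),\dots,\beta_c(M);e(M))$ belongs to the real vector space of dimension $c+1$
$$V=\Big\{(\beta_0,\dots,\beta_c;e)\ :\ \sum_i(-1)^i\beta_i=0\Big\}.$$

If $k$ is infinite, there is a part $y=y_1,\dots,y_{n-c}$ of a regular system of parameters with $\ell(M/yM)=e(M)$. We call the $R/(y)$-module $\overline M=M/yM$ an \emph{Artinian reduction} of $M$. If $k$ is finite, Artinian reductions are taken after the extension $R\to R[T]_{\n R[T]}$.

\begin{definition}
We let $s_i(M)\ge 1$ be the largest integer $s$ with $\delta_i(F_i)\subseteq\n^sF_{i-1}$. We let $\rho(M)$ be the least integer $r$ such that $\n^{r+1}\overline M=0$ for some Artinian reduction $\overline M$.
\end{definition}

The sequence $y$ is $M$-regular, so $\FF/y\FF$ is the minimal free resolution of $\overline M$. Hence $v(\overline M)=v(M)$ and $s_i(\overline M)\ge s_i(M)$. The exact sequences $M/\n^jM\xrightarrow{y_1}M/\n^{j+1}M\to M/(y_1M+\n^{j+1}M)\to0$ and induction give the coefficientwise inequality
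\begin{equation}\label{singh}
\sum_{j\ge0}\ell(M/\n^{j+1}M)z^j\ \le\ (1-z)^{c-n}\sum_{j\ge0}\ell(\overline M/\n^{j+1}\overline M)z^j .
\end{equation}

A \emph{degree sequence} is a strictly increasing sequence of integers $d=(d_0,\dots,d_c)$. It is \emph{normalized} if $d_0=0$. Sequences are compared entry by entry. We write $\varepsilon_0,\dots,\varepsilon_c$ for the standard basis of $\ZZ^{c+1}$ and $\one=(1,\dots,1)$. Put
$$\beta_i(d)=\prod_{l\ne i}\frac1{|d_l-d_i|},\qquad \pi(d)=\Big(\beta_0(d),\dots,\beta_c(d);\frac1{c!}\Big),\qquad h_d(j)=\sum_i(-1)^i\beta_i(d)\,\ell(R/\n^{j-d_i}).$$
Note that $\pi(d+\one)=\pi(d)$. Suppose that $\Psi$ is a polynomial with
$$\Psi(u)-\Psi(u+1)=\gamma\,\frac{(-u)^{c-1}}{(c-1)!}+\text{terms of lower degree}.$$
Then Lagrange interpolation gives
\begin{equation}\label{lagr}
\sum_i(-1)^i\beta_i(d)\Psi(d_i)=\frac{\gamma}{c!}.
\end{equation}
In particular $\pi(d)\in V$.

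Let $d$ be normalized, and let $\FF$ be any complex of finite free $R$-modules in degrees $0,\dots,c$ whose $i$-th differential has entries in $\n^{d_i-d_{i-1}}$. The classes of these entries in $P_{d_i-d_{i-1}}$ define a graded complex $\gr_d\FF$, whose $i$-th term is generated in degree $d_i$. The following is a case of a result of Robbiano and Valla \cite{RoV}; see \cite[Proposition 1.2]{RS}.

\begin{proposition}\label{lift}
If $\gr_d\FF$ is acyclic, then $\FF$ is acyclic and $H_0(\gr_d\FF)=\gr_\n(H_0(\FF))$.
\end{proposition}

Pure resolutions can be transferred to $R$ as in \cite[Section 2]{BEKS1}.

\begin{proposition}\label{pure}
For each normalized degree sequence $d$ there are a Cohen--Macaulay $R$-module $M(d)$ of codimension $c$ and a rational number $m_d>0$ such that $\gr_\n(M(d))$ has a pure resolution of type $d$ and
$$v(M(d))=m_d\,\pi(d),\qquad \ell(M(d)/\n^jM(d))=m_d\,h_d(j),\qquad s_i(M(d))=d_i-d_{i-1}.$$
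Moreover $M(d)/(x_{c+1},\dots,x_n)M(d)$ is an Artinian reduction killed by $\n^{d_c-c+1}$.
\end{proposition}

\begin{proof}
There is a graded free complex over $\ZZ[X_1,\dots,X_c]$, with $i$-th term generated in degree $d_i$, which over every field resolves a nonzero module of finite length (\cite[Section 5]{ES}, \cite[Remark 10.2]{BEKS2}). This module has top degree $d_c-c$. Its Betti numbers and length form a multiple of $\pi(d)$ by \cite{HK,HM}. Substitute $x_i$ for $X_i$, and apply Proposition \ref{lift} over $R$ and over $R/(x_{c+1},\dots,x_n)$.
\end{proof}

We now introduce the linear forms which define the cone.

\begin{definition}\label{forms}
Let $b=(b_0\le\dots\le b_c)$ be integers and let $i\neq j$ be indices in $\{0,\dots,c\}$. Choose a polynomial $\Psi$ with
$$\Psi(u)-\Psi(u+1)=\frac1{(c-1)!}\prod_{l\ne i,j}(b_l-u).$$
We define a linear form on $V$, independent of the choice of $\Psi$, by
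$$L_b^{ij}(\beta_0,\dots,\beta_c;e)=e-\sum_l(-1)^l\beta_l\Psi(b_l).$$
\end{definition}

\section{Inequalities from the blow-up}

This section is devoted to the proof of the following result.

\begin{theorem}\label{walls}
Let $b=(b_0\le\dots\le b_c)$ be integers.
\begin{enumerate}
\item If $1\le t\le c$ and $b_t-b_{t-1}\le s_t(M)$, then $L_b^{t-1,t}(v(M))\ge0$.
\item If $b_c-b_0\ge c+\rho(M)$, then $L_b^{0c}(v(M))\le0$.
\end{enumerate}
\end{theorem}

After passing to an Artinian reduction which attains $\rho(M)$, we may assume that $M$ has finite length, so $c=n$. We write $\beta_i=\beta_i(M)$ and $e=\ell(M)$. If $n=1$, the form is $e-\beta_0(b_1-b_0)$. In this case $M$ is a sum of $\beta_0$ cyclic modules with lengths between $s_1(M)$ and $1+\rho(M)$, and the theorem follows. So let $n\ge2$.

For every finitely generated $R$-module $T$, a finite free resolution of $T$ shows that
\begin{equation}\label{euler}
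\sum_j(-1)^j\ell(\Tor_j^R(M,T))=e\cdot\rank T .
\end{equation}
This holds for $n=1$ as well.

Let $Y\subseteq\PP^{n-1}_R$ be the blow-up of $\n$. Let $Y_0=\PP^{n-1}_k$ be the exceptional divisor, $\cO_Y(1)=\n\cO_Y$ its ideal, and $U=Y\setminus Y_0$ the punctured spectrum. Multiplication of binary linear forms defines a morphism $\varphi:(\PP^1)^{n-1}\to\PP^{n-1}$ over $\ZZ$. It is finite and flat of degree $\nu=(n-1)!$, and $\varphi^*\cO(1)=\cO(1,\dots,1)$.

Fix integers $z_1\le\dots\le z_{n-1}$. Following \cite[Theorem 6.1]{ES} and \cite{O}, let $\cE$ be the pull-back to $Y$ of the vector bundle $\varphi_*\cO(z_1-1,\dots,z_{n-1}-1)$, which has rank $\nu$. Put $\cE_u=\cE\otimes\cO_Y(1-u)$, so that $\cE_u=\n\cE_{u+1}\subseteq\cE_{u+1}$. Choose a polynomial $\Psi$ with $\nu(\Psi(u)-\Psi(u+1))=\prod_l(z_l-u)$.

The layer $\cE_{u+1}/\cE_u$ has the cohomology of $\cO(z_1-1-u,\dots,z_{n-1}-1-u)$ on $(\PP^1_k)^{n-1}$. By the K\"unneth formula:

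\begin{itemize}
\item[$(*)$] If $u$ is one of $z_1,\dots,z_{n-1}$, then $\cE_{u+1}/\cE_u$ has no cohomology. Otherwise it has cohomology only in degree $\#\{l: 1\le l\le n-1,\ z_l<u\}$. In both cases its Euler characteristic is $\nu(\Psi(u)-\Psi(u+1))$.
\end{itemize}

Let $D_u$ be the cone of $\RG(Y,\cE_u)\to\RG(U,\cE)$.

\begin{lemma}\label{vanish}
Let $1\le p\le n-1$.
\begin{enumerate}
\item If $u\le z_p+1$, then $\RG(Y,\cE_u)$ has cohomology only in degrees $\le p-1$.
\item If $u\ge z_p$, then $D_u$ has cohomology only in degrees $\ge p$.
\item The complex $\FF\otimes\RG(U,\cE)$ is exact.
\end{enumerate}
\end{lemma}

\begin{proof}
For $u'\ll0$ the sheaf $\cE_{u'}$ has no higher cohomology, by Serre's theorem. So the first assertion follows from $(*)$. The second also follows from $(*)$, because $D_u$ is the direct limit of the complexes $\RG(Y,\cE_{u'}/\cE_u)$ for $u'\to\infty$. The third holds because $\FF$ is exact on $U$.
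\end{proof}

Now choose two more integers $z_0\le z_1$ and $z_n\ge z_{n-1}$. For $z_0\le u\le z_n$ put
$$W^p_u=H^p(Y,\cE_u/\cE_{z_0}),\qquad W^p=W^p_{z_n},$$
and let $W^p_u=0$ for $u<z_0$. The degree in $(*)$ does not decrease with $u$. Therefore all the connecting maps of the sequences $0\to\cE_u/\cE_{z_0}\to\cE_{u+1}/\cE_{z_0}\to\cE_{u+1}/\cE_u\to0$ vanish. It follows that the $W_u^p$ form an increasing filtration of $W^p$, that $\n W^p_{u+1}\subseteq W^p_u$, and that
\begin{equation}\label{lengths}
\ell(W^p_u)=(-1)^p\nu\big(\Psi(z_p)-\Psi(u)\big)\quad\text{for } z_p\le u\le z_{p+1},\qquad W^p=W^p_{z_{p+1}}.
\end{equation}

Consider the exact triangle $A\to B\to C$, where
$$A=\FF\otimes\RG(Y,\cE_{z_0}),\qquad B=\FF\otimes\RG(Y,\cE_{z_n}),\qquad C=\FF\otimes\RG(Y,\cE_{z_n}/\cE_{z_0}).$$
Let $\kappa$ be the length of the image of $H_0(A)\to H_0(B)$. Filtering by the degree in $\FF$ gives a spectral sequence of modules of finite length
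$$E^1_{i,p}=F_i\otimes W^p\ \Longrightarrow\ H_{i-p}(C).$$
Its first differential is $\delta\otimes1$, and all its differentials lower $i$. Let $\theta$ be the sum, over all pages, of the lengths of the images of the differentials from total degree $1$ to total degree $0$.

\begin{lemma}\label{identity}
We have $\ \nu\big(e-\sum_{i=0}^n(-1)^i\beta_i\Psi(z_i)\big)=\kappa-\theta$.
\end{lemma}

\begin{proof}
By Lemma \ref{vanish}(1), $\RG(Y,\cE_{z_0})$ is a module, and it has rank $\nu$. So $A$ has homology only in degrees $\ge0$, with Euler characteristic $\nu e$ by (\ref{euler}). By parts (2) and (3) of the same lemma, $H_j(B)=H_{j+1}(\FF\otimes D_{z_n})=0$ for $j\ge1$. The long exact sequence of the triangle now gives
$$\sum_{j\ge1}(-1)^{j-1}\ell(H_j(C))=\nu e-\kappa .$$
Let $E_j$ be the length of the part of $E^1$ of total degree $j$. By (\ref{lengths}),
$$\sum_{j\ge1}(-1)^{j-1}E_j=-\sum_i(-1)^i\beta_i\sum_{p<i}(-1)^p\ell(W^p)=\nu\sum_i(-1)^i\beta_i\Psi(z_i).$$
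The second sum exceeds the first by $\theta$, since a differential between two positive total degrees does not change such an alternating sum.
\end{proof}

\begin{lemma}\label{kappa}
If $z_n-z_0\ge n+\rho(M)$, then $\kappa=0$.
\end{lemma}

\begin{proof}
Write $z_n-z_0=n-1+a$, so that $\n^aM=0$. The module $H_0(A)=M\otimes H^0(Y,\cE_{z_0})$ is generated by tensors $x\otimes\sigma$. A section $\sigma:\cO_Y\to\cE_{z_0}$ extends to a map $\cO_Y(1-n-a)\to\cE_{z_n}$. So it is enough to show that the inclusion $\cO_Y\subseteq\cO_Y(1-n-a)$ induces the zero map on $H_0(\FF\otimes\RG(Y,-))$.

This inclusion factors through $\cO_Y(1-n)$, which is the dualizing sheaf of $Y$ over $R$. We have $\RG(Y,\cO_Y(u))=\n^u$ for $u\ge0$. Hence Grothendieck duality identifies the map $\RG(Y,\cO_Y(1-n))\to\RG(Y,\cO_Y(1-n-a))$ with the restriction $\mathbf R\!\Hom_R(R,R)\to\mathbf R\!\Hom_R(\n^a,R)$. Tensoring with $\FF$ and taking $H_0$, we get the restriction $\Hom_R(R,M)\to\Hom_R(\n^a,M)$. It is zero because $\n^aM=0$.
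\end{proof}

\begin{proof}[Proof of Theorem \ref{walls}]
For (2), take $z_i=b_i$ for all $i$. Lemmas \ref{identity} and \ref{kappa} give $\nu L_b^{0n}(v(M))=-\theta\le0$.

For (1), let $z_1,\dots,z_{n-1}$ be the entries of $b$ other than $b_{t-1}$ and $b_t$. Put $z_0=b_0$ and $z_n=b_n$. Then
$$b_i=z_{i+1}\ \ (i\le t-2),\qquad z_{t-1}\le b_{t-1}\le b_t\le z_t,\qquad b_i=z_{i-1}\ \ (i\ge t+1).$$
Write $W=W^{t-1}$ and $W_u=W^{t-1}_u$. By Lemma \ref{identity} and (\ref{lengths}), we have $\nu L_b^{t-1,t}(v(M))=\kappa-\theta+\Theta$, where
\begin{align*}
\Theta&=\nu\sum_i(-1)^i\beta_i\big(\Psi(z_i)-\Psi(b_i)\big)\\
&=\sum_{i\le t-2}\beta_i\ell(W^i)+\beta_{t-1}\ell(W_{b_{t-1}})+\beta_t\ell(W/W_{b_t})+\sum_{i\ge t+1}\beta_i\ell(W^{i-1}).
\end{align*}
It remains to prove that $\theta\le\Theta$.

A differential counted in $\theta$ goes from a position $(i,i-1)$ to a position $(i',i')$ with $i'<i$. Those with $i\ge t+1$ contribute in total at most the last sum. Those with $i'\le t-2$ contribute at most the first sum. The only other one is $\delta_t\otimes1:F_t\otimes W\to F_{t-1}\otimes W$. Since $b_t-b_{t-1}\le s_t(M)$, it maps $F_t\otimes W_{b_t}$ into $F_{t-1}\otimes W_{b_{t-1}}$. So the length of its image is at most the sum of the two middle terms.
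\end{proof}

\section{Decomposition along short chains}

We return to modules of arbitrary dimension.

\begin{definition}
A \emph{short chain} is a nonempty totally ordered set of normalized degree sequences whose least and greatest elements differ by at most one in each entry. A maximal short chain is called an \emph{alcove}.
\end{definition}

If $d\le d'\le d+\one$ are degree sequences, one can pass from $d$ to $d'$ through degree sequences by raising one entry at a time, from right to left. Hence an alcove has the form $d^0<\dots<d^c$, where each step raises one entry by one and each of the entries $1,\dots,c$ is raised once.

We extend an alcove to all indices by $d^{m+c+1}=d^m+\one$. In this \emph{periodic sequence}, any $c+1$ consecutive steps are $\varepsilon_0,\dots,\varepsilon_c$ in some order, and any $c+1$ consecutive terms give the same set of vectors $\pi(d^m)$. Conversely, every doubly infinite sequence of degree sequences with this property of its steps comes from an alcove, up to renumbering. The name is borrowed from the affine Weyl group of type $A_c$.

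\begin{lemma}\label{sign}
Let $a$ and $d$ be degree sequences with $a\le d\le a+\one$ and $d_i=a_i$. Let $j\ne i$ and $b=a+\varepsilon_j$. If $d_j=b_j$, then $L^{ij}_b(\pi(d))=0$. If $d_j=a_j$, then $L^{ij}_b(\pi(d))$ is negative for $i<j$ and positive for $i>j$.
\end{lemma}

\begin{proof}
By (\ref{lagr}) we have $L^{ij}_b(\pi(d))=\sum_l(-1)^l\beta_l(d)(\Psi(d_l)-\Psi(b_l))$. Since $\Psi(b_l+1)=\Psi(b_l)$ for $l\neq i,j$, only the term $l=j$ can be nonzero. When $d_j=a_j$, this term is a positive multiple of $(-1)^j\prod_{l\ne i,j}(a_l-a_j)$. The product has $j-1$ negative factors if $i<j$, and $j$ negative factors if $i>j$.
\end{proof}

Let $s=(s_1,\dots,s_c)$ be positive integers and let $K$ be an integer. We denote by $\Delta(s,K)$ the finite set of normalized degree sequences with $d_i-d_{i-1}\ge s_i$ for all $i$ and $d_c\le K$. We denote by $\cC(s,K)\subseteq V$ the closed convex cone defined by
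$$L_b^{t-1,t}\ge0\ \text{ whenever } b_t-b_{t-1}\le s_t,\qquad L_b^{0c}\le0\ \text{ whenever } b_c-b_0\ge K,$$
where $b$ runs over the weakly increasing integer sequences. By Theorem \ref{walls} and Proposition \ref{pure}, $\pi(d)\in\cC(s,K)$ for every $d\in\Delta(s,K)$.

\begin{proposition}\label{fan}
Every nonzero $v\in\cC(s,K)$ has a unique expression $v=\sum\lambda_d\pi(d)$ in which the $\lambda_d$ are positive and $d$ runs over a short chain. This chain is contained in $\Delta(s,K)$. If $v$ is rational, so are the $\lambda_d$.
\end{proposition}

\begin{proof}
Fix an integer $K'\ge\max\{K,c+1\}$, and put $\cC=\cC((1,\dots,1),K')\supseteq\cC(s,K)$. Consider the alcoves all of whose elements have $d_c\le K'$. There are finitely many, and there is at least one. The vectors $\pi(d)$ of each of them span a subcone of $\cC$, which we call a \emph{cell}.

\smallskip
\emph{Step 1: the facets of a cell.} Let $(d^m)$ be the periodic sequence of a cell. Fix $m$ and write
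$$d^m=d^{m-1}+\varepsilon_i,\qquad b=d^{m+1}=d^m+\varepsilon_j .$$
Apply Lemma \ref{sign} with $a=d^m$. The form $L^{ij}_b$ vanishes on $\pi(d^{m+1}),\dots,\pi(d^{m+c})$ and does not vanish on $\pi(d^m)$. Since $m$ is arbitrary, the $c+1$ vectors of the cell are a basis of $V$, and $L_b^{ij}$ defines the facet opposite to $\pi(d^m)$.

Put $d'=b-\varepsilon_i$. Suppose first that $d'$ is a degree sequence with $d'_c-d'_0\le K'$. Exchange the two steps $\varepsilon_i,\varepsilon_j$ in each period, so that $d^m$ is replaced by $d'$. We obtain a second cell with the same facet, and repeating the exchange gives back the first cell. Lemma \ref{sign}, with $a=d'$ and with $i,j$ interchanged, shows that $L_b^{ij}$ has opposite signs on $\pi(d^m)$ and $\pi(d')$. So these two \emph{neighbours} lie on opposite sides of their common facet.

Otherwise, either $i\ge1$ and $b_i-b_{i-1}=1$, or $i=0$ and $b_c-b_0=K'$. The sequence $d^{m-1}=b-\varepsilon_i-\varepsilon_j$ is strictly increasing, and its last and first entries differ by at most $K'$. This forces $j=i-1$ in the first case and $j=c$ in the second. Hence $L^{ij}_b$ is one of the forms defining $\cC$, and the facet does not meet the interior of $\cC$.

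\smallskip
\emph{Step 2: the cells triangulate $\cC$.} We use a standard argument (compare \cite[Section 4.5]{DRS}). Call an interior point of $\cC$ \emph{general} if it lies on no hyperplane spanned by a facet of a cell. After a small perturbation, the segment joining two general points meets no face of codimension $\ge2$ of any cell. By Step 1, the segment leaves a cell through a facet exactly when it enters the corresponding neighbour. So the number of cells containing a general point is constant. It is positive, and therefore the cells cover $\cC$.

To compute this number, let $o=(0,1,\dots,c)$. For $d$ normalized, the ratio $e/\beta_0$ of the vector $\pi(d)$ is $d_1\cdots d_c/c!$. It is at least $1$, with equality only for $d=o$. Thus $\pi(o)$ lies only in those cells whose alcove contains $o$. There is just one such alcove, since it must start at $o$ and raise the entries from right to left. Looking at general points near $\pi(o)$, we see that the number is $1$.

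Suppose now that $v$ lies in two cells. Take a ball around $v$ which meets only those facets that contain $v$. Inside the ball, join general points of the two cells by a segment as above. The segment runs through a sequence of cells in which consecutive ones are neighbours across a facet containing $v$. So $v$ has the same expression in all of them.

This proves the existence of the expression. It also proves uniqueness, because $K'$ can be taken so large that two given short chains lie in alcoves of the family. Rationality follows from the linear independence in Step 1.

\smallskip
\emph{Step 3: the chain lies in $\Delta(s,K)$.} Let $(i,j)$ be one of the pairs $(t-1,t)$, or the pair $(c,0)$. In the periodic sequence of a cell containing $v$, take the $c+1$ terms which follow a step $\varepsilon_i$, and express $v$ in terms of them. Let $a$ be the first term with a positive coefficient. Every term $d$ with a positive coefficient satisfies $a\le d\le a+\one$ and $d_i=a_i$. Put $b=a+\varepsilon_j$.

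If $(i,j)=(t-1,t)$, Lemma \ref{sign} gives $L_b^{t-1,t}(v)<0$. Hence $b_t-b_{t-1}>s_t$, and so $d_t-d_{t-1}\ge a_t-a_{t-1}\ge s_t$.

If $(i,j)=(c,0)$, the lemma gives $L_b^{0c}(v)>0$. Hence $b_c-b_0<K$, and so $d_c-d_0\le a_c-a_0\le K$.
\end{proof}

Combining Theorem \ref{walls} and Proposition \ref{fan}, we obtain the first main result.

\begin{theorem}\label{main}
Let $M$ be a Cohen--Macaulay module of codimension $c\ge1$ over a regular local ring. There are a unique short chain $\Sigma$ and unique positive rational numbers $\lambda_d$ such that
$$(\beta_0(M),\dots,\beta_c(M);e(M))=\sum_{d\in\Sigma}\lambda_d\,\pi(d).$$
Every $d\in\Sigma$ satisfies $d_i-d_{i-1}\ge s_i(M)$ for $i=1,\dots,c$, and $d_c\le c+\rho(M)$.
\end{theorem}

Direct sums of the modules $M(d)$ give the converse.

\begin{corollary}\label{cone}
Let $1\le c\le\dim R$ and let $v\in V$ be nonzero and rational. The following conditions are equivalent:
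\begin{enumerate}
\item a positive multiple of $v$ equals $v(M)$ for some Cohen--Macaulay $R$-module $M$ of codimension $c$ with $s_i(M)\ge s_i$ for all $i$ and $c+\rho(M)\le K$;
\item $v$ is a nonnegative combination of the vectors $\pi(d)$ with $d\in\Delta(s,K)$;
\item $v\in\cC(s,K)$.
\end{enumerate}
\end{corollary}

In the notation of Theorem \ref{main}, choose an integer $m>0$ such that all the numbers $m\lambda_d/m_d$ are integers. We call
$$N=\bigoplus_{d\in\Sigma}\gr_\n(M(d))^{\,m\lambda_d/m_d}$$
a \emph{graded model} of $M^m$. It is generated in degree zero, it has the Betti numbers and the multiplicity of $M^m$, its $i$-th differential has order at least $s_i(M)$, and its regularity is at most $\rho(M)$.

Linear inequalities among these invariants therefore pass from the graded to the local case. For example, Erman \cite{Er} proved that $\beta_i\ge\binom ci\beta_0$ for every graded module of codimension $c$ which is generated in degree zero, has relations in degrees $\ge s$, and has regularity at most $2s-2$. Applying this to $N$ we get:

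\begin{corollary}
If $\rho(M)\le2s_1(M)-2$, then $\beta_i(M)\ge\binom ci\beta_0(M)$ for all $i$.
\end{corollary}

We turn to the multiplicity bounds and to the criterion for homogeneous type.

\begin{theorem}\label{mult}
Put $\sigma_i=\sum_{l\le i}s_l(M)$ and $\tau_i=c+\rho(M)-\sum_{l>i}s_l(M)$. Then $\sigma_c\le c+\rho(M)$ and
$$\frac{\beta_0(M)}{c!}\prod_{i=1}^c\sigma_i\ \le\ e(M)\ \le\ \frac{\beta_0(M)}{c!}\prod_{i=1}^c\tau_i .$$
The lower bound is attained if and only if $\gr_\n(M)$ has a pure resolution of type $\sigma=(0,\sigma_1,\dots,\sigma_c)$. In this case $M$ is of homogeneous type. This happens, in particular, when $\sigma_c=c+\rho(M)$.
\end{theorem}

\begin{proof}
Every $d\in\Sigma$ satisfies $\sigma_i\le d_i\le\tau_i$ for $i\geq 1$, and the ratio $e/\beta_0$ of $\pi(d)$ is $d_1\cdots d_c/c!$. This gives the inequalities, and the two bounds agree when $\sigma_c=c+\rho(M)$. If $\gr_\n(M)$ is pure of type $\sigma$, the lower bound is attained by \cite{HM}.

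Conversely, suppose that the lower bound is attained. Then $\Sigma=\{\sigma\}$, so $v(M)$ is a multiple of $\pi(\sigma)$. By Proposition \ref{lift}, it is enough to prove that $\gr_\sigma\FF$ is acyclic. We may assume that $k$ is infinite. We will show that $\gr_\sigma(\FF/y\FF)$ has homology of finite length, where $M/yM$ is an Artinian reduction. It follows that $\gr_\sigma\FF$ is exact outside a closed set of codimension $\ge c$. Since its length is $c$, it is then acyclic by the Buchsbaum--Eisenbud criterion \cite[Theorem 1.4.13]{BH}.

So we replace $M$ by $M/yM$, keeping the sequence $\sigma$, and assume $c=n$. For $n=1$ we have $M\cong(R/\n^{\sigma_1})^{\beta_0}$ and the claim is clear. For $n\ge2$ we use the notation of Section 2. The sheaves $\cF_i=F_i\otimes\cO_Y(-\sigma_i)$ form a complex $\cF$ on $Y$, whose restriction to $Y_0$ is the sheafification of $\gr_\sigma\FF$. It suffices to prove that $\cF$ is exact.

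Choose $z_l\in\{\sigma_l-1,\sigma_l\}$ for $l=1,\dots,n-1$. Let $\cG=\cF\otimes\cE(1)$, so that $\cG_i=F_i\otimes\cE_{\sigma_i}$. By Lemma \ref{vanish}, $\RG(Y,\cE_{\sigma_i})$ has cohomology only in degrees $\le i$, and $D_{\sigma_i}$ has cohomology only in degrees $\ge i-1$. The first fact shows that $\RG(Y,\cG)$ has homology only in degrees $\ge0$. The second, together with the exactness of $\cG$ on $U$, shows that it has homology only in degrees $\le0$.

Comparing $\cG$ with its subcomplex $\FF\otimes\cE_0$, and using (\ref{euler}) and $(*)$, we find that the Euler characteristic of $\RG(Y,\cG)$ is
$$\nu\Big(e-\sum_i(-1)^i\beta_i\Psi(\sigma_i)\Big).$$
This is zero by (\ref{lagr}). Hence $\RG(Y,\cG)=0$.

Now view $\cF$ as a complex on $\PP_R^{n-1}$. By the projection formula, $\varphi^*\cF\otimes\cO(z_1,\dots,z_{n-1})$ has no hypercohomology on $(\PP^1_R)^{n-1}$, for each of the $2^{n-1}$ choices of the $z_l$. Two consecutive twists generate the derived category of a projective line over any base. Applying this to each factor, we get that $\varphi^*\cF$ is exact. Since $\varphi$ is faithfully flat, $\cF$ is exact.
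\end{proof}

\section{Extremal Hilbert--Samuel functions}

In this section $k$ has characteristic zero. For $i=1,\dots,c$ we consider the linear form $r_i=\beta_i-\beta_{i+1}+\cdots$ on $V$. Its value on $v(M)$ is the rank of $\delta_i$.

The first lemma extends a well-known bound for parameter ideals on generalized Cohen--Macaulay modules (see \cite{SV}), which is the case where $\FF$ is a Koszul complex.

\begin{lemma}\label{tensor}
Let $M$ have finite length. Let $T$ be a finitely generated $R$-module such that $H^p_\n(T)$ has finite length for $p<n$. Then
$$\ell(M\otimes T)\le e(M)\rank T+\sum_{p=0}^{n-1}r_{p+1}(v(M))\,\ell(H^p_\n(T)).$$
\end{lemma}

\begin{proof}
The homology of $\FF\otimes T$ has finite length, so there is a spectral sequence $F_i\otimes H^p_\n(T)\Rightarrow\Tor^R_{i-p}(M,T)$. Its part of total degree $j\ge1$ has finite length $E_j$. As in Lemma \ref{identity},
$$\sum_{j\ge1}(-1)^{j-1}E_j\ \ge\ \sum_{j\ge1}(-1)^{j-1}\ell(\Tor^R_j(M,T)).$$
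The left side is the sum over $p$ in the statement. By (\ref{euler}), the right side is $\ell(M\otimes T)-e(M)\rank T$.
\end{proof}

Next we construct the modules $T$ to which the lemma will be applied.

\begin{lemma}\label{test}
Let $0=a_0<a_1<\dots<a_n$ and $j\ge1$ be integers, and put $a_{n+1}=\infty$. There is a graded $P$-module $T=P^\mu/Z$, with $\mu\ge1$ and $Z\subseteq\m^jP^\mu$, with the following property. If $H^p_\m(T)_{j-1-u}\ne0$, then either $p=0$ and $0\le u<a_1$, or $p\ge1$ and $a_p<u<a_{p+1}$.
\end{lemma}

\begin{proof}
Let $S=P[X_0]$ and $\PP^n=\operatorname{Proj}S$. By Bott's theorem there is a bundle $\mathcal B$ on $\PP^n$, a twist of a Schur functor of the universal quotient bundle, which is supernatural with roots $-a_1,\dots,-a_n$ (see \cite[Theorem 5.6]{ES0} and \cite[Section 6]{ES}). Thus $H^0(\mathcal B(-u))\ne0$ only for $u<a_1$, and for $p\ge1$ we have $H^p(\mathcal B(-u))\ne0$ only for $a_p<u<a_{p+1}$. Let $\mu=\rank\mathcal B$ and
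$$\Gamma=\bigoplus_{t\ge1}H^0(\mathcal B(t)).$$

The multiplicative group acts on $\PP^n$ by scaling $X_0$, and it acts on $\mathcal B$. On the fibre of the quotient bundle at $(1:0:\dots:0)$ it acts by scalars, so the same is true for $\mathcal B$. The sections of $\mathcal B$ on the affine space $X_0\ne0$ form a graded projective module. Hence they have a basis of eigenvectors, all of the same weight, which we normalize to be $0$. In this basis
$$\Gamma[X_0^{-1}]=\bigoplus_{w\in\ZZ}P^\mu X_0^w,\qquad \Gamma=\bigoplus_{w\in\ZZ}Z_wX_0^w,$$
where the $Z_w$ are graded submodules of $P^\mu$. A nonzero element of $Z_w$ of degree $q$ gives an element of $\Gamma$ of degree $q+w$, so $q+w\ge1$. Therefore $Z=Z_{1-j}$ is contained in $\m^jP^\mu$.

The $P$-module $T=P^\mu/Z$ is a direct summand of $\Gamma[X_0^{-1}]/\Gamma$, and its component of degree $j-1-u$ lies in degree $-u$ there. Since $X_0$ is a nonzerodivisor on $\Gamma$,
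$$H^p_\m(\Gamma[X_0^{-1}]/\Gamma)=H^{p+1}_{S_+}(\Gamma).$$
The right side is $\bigoplus_{t\le0}H^0(\mathcal B(t))$ for $p=0$, and $\bigoplus_{t\in\ZZ}H^p(\mathcal B(t))$ for $p\ge1$. The assertion follows.
\end{proof}

We can now prove the second main result, in a slightly more general form than the one announced.

\begin{theorem}\label{HS}
Let $M$ be a Cohen--Macaulay module of codimension $c\ge1$ over a regular local ring of residue characteristic zero. Let $w=\sum_d\lambda_d\pi(d)$ be a positive combination along a short chain. Assume that $e(M)\le e(w)$ and $r_i(v(M))\le r_i(w)$ for all $i$. Then
$$\ell(M/\n^jM)\le\sum_d\lambda_d\,h_d(j)\quad\text{for all } j\ge1 .$$
In particular, if $N$ is a graded model of $M^m$, then $m\,\ell(M/\n^jM)\le\ell(N/\m^jN)$ for all $j$.
\end{theorem}

\begin{proof}
We have $\sum_{j\geq 0}h_d(j+1)z^j=(1-z)^{-n-1}\sum_i(-1)^i\beta_i(d)z^{d_i}$. By (\ref{singh}) we may therefore assume $c=n$. After completing, we may also assume $R=k[[X_1,\dots,X_n]]$.

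Fix $j$. Let $a$ be the least element of the chain, and take $T$ as in Lemma \ref{test}. Define a linear form on $V$ by
$$\Lambda=(\rank T)\,e+\sum_{p=0}^{n-1}\ell(H^p_\m(T))\,r_{p+1}.$$
The module $M\otimes_PT$ maps onto $(M/\n^jM)^\mu$. Lemma \ref{tensor}, applied to $R\otimes_PT$, and the hypothesis give
$$\mu\,\ell(M/\n^jM)\le\Lambda(v(M))\le\Lambda(w).$$
It remains to show that $\Lambda(\pi(d))=\mu\,h_d(j)$ for every normalized degree sequence $d$ with $a\le d\le a+\one$.

Let $p_T$ be the Hilbert polynomial of $T$, and choose a polynomial $\Psi$ with $\Psi(u)-\Psi(u+1)=p_T(j-1-u)$. Put
$$g(u)=\mu\,\ell(P/\m^{j-u})-\Psi(u).$$
For $u\ge0$, the modules $T$ and $P^\mu$ agree in degree $j-1-u$. So the Grothendieck--Serre formula \cite[Theorem 4.4.3]{BH} gives
$$g(u)-g(u+1)=\sum_p(-1)^p\dim_kH^p_\m(T)_{j-1-u}\qquad(u\ge0).$$
By Lemma \ref{test}, it follows that
$$g(a_i)=g(a_i+1)\quad(1\le i\le n),\qquad \sum_{p<i}(-1)^p\ell(H^p_\m(T))=g(0)-g(a_i)\quad(0\le i\le n).$$
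The second formula shows that $\Lambda=(\rank T)\,e+\sum_i(-1)^i\beta_i\,g(a_i)$ on $V$. The first, together with $d_0=a_0$, shows that $g(a_i)=g(d_i)$ for all $i$. Using (\ref{lagr}) with $\gamma=\rank T$, we obtain
$$\Lambda(\pi(d))=\frac{\rank T}{n!}+\mu\,h_d(j)-\sum_i(-1)^i\beta_i(d)\Psi(d_i)=\mu\,h_d(j).$$
For the last assertion take $w=v(M)$, decomposed as in Theorem \ref{main}.
\end{proof}

For rational $w$ the bound is sharp up to multiples, for all $j$ at once, since a direct sum of modules $M(d)$ attains it. When the chain has a single element, the theorem compares $M$ with any graded module having a pure resolution. Taking $d=(0,D,2D,\dots,cD)$, we get the following.

\begin{corollary}\label{CI}
Let $R$ have residue characteristic zero, let $I$ be generated by a regular sequence of length $c$, and put $A=R/I$. If $e(A)\le D^c$ for a positive integer $D$, then coefficientwise
$$\sum_{j\ge0}\ell(A/\n^{j+1}A)z^j\ \le\ \frac{(1-z^D)^c}{(1-z)^{n+1}} .$$
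\end{corollary}

\begin{example}
(1) The ring $A=k[[t^{19},t^{26},t^{34},t^{40}]]$ has codimension three and five defining equations, and it is not of homogeneous type \cite[Example 1.11]{RS}. The Ap\'ery set of the semigroup with respect to $19$ is
$$0,\,26,\,34,\,40,\,52,\,60,\,66,\,68,\,74,\,80,\,86,\,92,\,94,\,100,\,108,\,120,\,126,\,134,\,160.$$
It is symmetric, so $A$ is Gorenstein and $v(A)=(1,5,5,1;19)$. The decomposition of Theorem \ref{main} is
$$60\,v(A)=10\,(1,7,7,1;14)+(5,32,30,3;80)+42\,(1,4,4,1;20)+(3,30,32,5;80),$$
along the alcove $(0,3,4,7)<(0,3,4,8)<(0,3,5,8)<(0,4,5,8)$.

Hence every module $M$ of finite length with $v(M)=(1,5,5,1;19)$ has $\rho(M)\ge5$. By Theorem \ref{HS}, its lengths $\ell(M/\n^jM)$ for $j=1,\dots,6$ are at most
$$1,\quad4,\quad10,\quad\tfrac{31}2,\quad\tfrac{109}6,\quad19 .$$
The ring $A/(t^{19})$ has Hilbert function $(1,3,6,5,3,1)$, so its lengths are $1,4,10,15,18,19$. Thus it has both the least socle degree and the largest Hilbert--Samuel function among all modules of finite length with these Betti numbers and this length.

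\smallskip
(2) No choice of graded model can give equality in Theorem \ref{HS} for every $M$. The complete intersection $A=k[[x,y]]/(xy,x^2-y^4)$ has $v(A)=(1,2,1;6)$ and Hilbert function $(1,2,1,1,1)$. We have
$$(1-z)^2(1+2z+z^2+z^3+z^4)=1-2z^2+z^3-z^5+z^6 .$$
So a graded module with $m$ times this Hilbert function has $\beta_1\ge3m$, whereas $\beta_1(A^m)=2m$. Here the decomposition is $5\,v(A)=(3,5,2;15)+(2,5,3;15)$, along $(0,2,5)<(0,3,5)$. The graded model of $A^m$ has Hilbert function $m\cdot(1,2,2,1)$.
\end{example}

\end{document}
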